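\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm1}{Theorem}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\newtheorem*{fact}{Fact}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\title{On virtually fibering Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a one-cusped orientable hyperbolic $3$-manifold. We show that all but finitely many Dehn fillings $N(s)$ have a fibered cover whose degree and fiber genus are at most a constant times the length of $s$, and in which the core of the filling lifts to a closed braid. It follows that every slope on $N$ bounds a virtual fiber, and that Thurston's method for fibering branched covers applies to every hyperbolic knot.
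\end{abstract}
\maketitle

Every closed hyperbolic $3$-manifold has a finite cover which fibers over the circle, by work of Agol \cite{Ag08,Ag13} and Wise \cite{Wi}. Their proof supplies no estimate for the degree of the cover or the genus of the fiber, and it does not say how the fibers meet a given knot. Here we control all three for the Dehn fillings of an arbitrary one-cusped manifold.

Throughout, $N$ is a compact orientable $3$-manifold whose boundary is a torus and whose interior is hyperbolic of finite volume. Fix a norm $|\cdot|$ on $H_1(\partial N;\mathbb{R})$. For nonzero $s\in H_1(\partial N;\Z)$ let $N(s)$ be the Dehn filling along $s$. If $s$ is $n$ times a primitive class, this is an orbifold whose core has cone angle $2\pi/n$.

\begin{thm}\label{main}
There is a constant $C=C(N)$ such that for all but finitely many $s\in H_1(\partial N;\Z)$, the filling $N(s)$ has a manifold cover of degree at most $C|s|$ which fibers over $S^1$. The fibers have genus at most $C|s|$ and are transverse to the entire preimage of the core.
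\end{thm}

To our knowledge, no polynomial bound on the degree was previously available for general $N$. The transversality appears to be new even with no bound on the degree. For $s=n\alpha$ every manifold cover has degree at least $n$, so the linear order cannot be improved in the theorem as stated.

The proof has three steps. In Section \ref{sec:sparse} we study lifts of a quasi-Fuchsian surface $T\subset N$, and find covers in which a family of lifts meets every filling curve exactly once. Cutting two such covers along these families and regluing them crosswise adds their filling classes. In Section \ref{sec:windows} we construct a norm-minimizing family of lifts which meets every cusp of a cover, and which remains minimizing when the cover is reglued elsewhere. In Section \ref{sec:fibering} we apply a virtual fibering theorem once, to finitely many such covers simultaneously. This gives a finite set of blocks, every cyclic concatenation of which fibers. About $|s|$ blocks are needed to realize $s$.

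Thurston observed that a virtual fibering transverse to a link pulls back to branched covers. DeBlois \cite{De} used this to find a fibered cover of the doubled tetrus, of degree $6$ and fiber genus $19$, and Agol--Boyer--Zhang \cite{ABZ} applied it to branched covers of Montesinos links. In those papers the transverse fibering comes from a Seifert fibered space. For general $N$, Cooper--Long found surface subgroups in almost all fillings \cite{CL01}, and Haken covers of many fillings when $N$ is not fibered \cite{CL99}. Kim--Sun \cite{KS} give lower bounds for the degree of a fibered cover. We borrow the tubing construction of Freedman--Freedman \cite{FF} and Cooper--Long, and rely on theorems of Wise, Herrmann \cite{He} and Kielak \cite{Ki}. Liu \cite{Liu} earlier concatenated differently foliated sutured blocks, for another purpose.

Taking $s$ to be a large multiple of $\alpha$ in Theorem \ref{main} and removing the cores gives the following. Compare \cite{Ma}, on slopes which virtually bound essential surfaces.

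\begin{cor}
For every slope $\alpha$ on $\partial N$, some finite cover of $N$ fibers over $S^1$ in such a way that every boundary curve of the fiber covers $\alpha$.
\end{cor}

Thurston's observation now applies to any hyperbolic knot.

\begin{cor}\label{branched}
Let $\Sigma_n$ be the $n$-fold cyclic branched cover of a hyperbolic knot $K\subset S^3$. There are $C$ and $m_0$ such that whenever $n$ has a divisor $m\geq m_0$, the manifold $\Sigma_n$ has a cover of degree at most $Cm$ which fibers transversely to the branch locus. In particular, for each $\epsilon>0$ there is $D$ such that $\Sigma_n$ has a fibered cover of degree at most $D$ for all $n$ in a set of density at least $1-\epsilon$.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the knot exterior and $m$ times the meridian. Remove the cores and pull the resulting cover back to the $n$-fold cyclic cover of the exterior. There the meridians lift to closed curves which bound the fibers, so the cover and its fibering extend over $\Sigma_n$. The density of integers with no prime factor in $[m_0,X]$ tends to $0$ as $X\to\infty$.
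\end{proof}

Some exceptional $n$ must be allowed. If $K$ is fibered with fiber group $F$ and monodromy $h$, then $\pi_1\Sigma_n=F/\langle\!\langle x^{-1}h^n(x)\rangle\!\rangle$. For a prime $n$ large compared with $D$, a permutation representation of $F$ of degree at most $D$ which is fixed by $h^n$ is fixed by $h$, and so factors through $\pi_1S^3$. Thus $\Sigma_n$ is a rational homology sphere with no nontrivial connected cover of degree at most $D$.

We do not compute $C(N)$, and our argument does not treat several cusps. It would be interesting to know whether the linear bound can be improved for primitive $s$.

\section{Sparse surfaces in finite covers}\label{sec:sparse}

Covers are finite unless otherwise stated, and may be disconnected. Write $\pi=\pi_1N$. We use the following consequences of tameness and of \cite{Ag13,Wi,CDW}; see \cite{AFW}. A finitely generated subgroup of a finite-volume hyperbolic $3$-orbifold group is separable, and is geometrically finite unless it is a virtual fiber group. A geometrically finite subgroup of $\pi$ is a retract of a finite-index subgroup. We also need the following; see \cite{CS}, \cite[Lemma 2.3]{CL01} and \cite[\S 5]{MZ}.

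\begin{thm1}[Culler--Shalen, Cooper--Long]
There are two distinct slopes on $\partial N$, each the boundary slope of a connected, orientable, properly embedded quasi-Fuchsian surface.
\end{thm1}

Here \emph{quasi-Fuchsian} means essential and geometrically finite, with no accidental parabolics. Fix one such surface $T$, let $d$ be a primitive class of its slope, and let $\Delta(s)$ be the algebraic intersection number $d\cdot s$. Curves on $\partial N$ are taken straight in a flat metric.

In the universal cover $\widetilde N$, call the lifts of $T$ \emph{sheets} and the boundary components \emph{planes}. The sheets are the edges of a dual tree, in which we measure distance between midpoints. A plane $c$ meets the sheets in parallel lines, no two in the same sheet, because distinct boundary lines of a sheet have trivially intersecting stabilizers. So the sheets meeting $c$ form a line $A_c$ in the tree.

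\begin{lemma}\label{kappa}
There is an integer $\kappa\geq1$ with the following properties.
\begin{enumerate}
\item If $c\neq c'$, then $A_c$ and $A_{c'}$ share fewer than $\kappa$ edges.
\item A loxodromic element of $\pi$ stabilizes fewer than $\kappa$ sheets. Up to the action of $\pi$, only finitely many pairs of sheets are stabilized by a common loxodromic.
\item A nontrivial element stabilizing $c$ stabilizes no sheet outside $A_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\widetilde N$ as the complement of disjoint open horoballs in $\mathbb{H}^3$. For a sheet $e$, let $H(e)$ be the convex hull of the limit set of its stabilizer. This stabilizer acts cocompactly on $H(e)\cap\widetilde N$, so these sets form a locally finite family. Since $N$ is compact, each point lies in fewer than some number $\kappa$ of them, and there are finitely many orbits of pairs which meet.

If $e$ is in $A_c\cap A_{c'}$, then $H(e)$ contains the geodesic joining the centers of the two horoballs. If a loxodromic stabilizes $e$, then $H(e)$ contains its axis. Each such geodesic meets $\widetilde N$, which gives (1) and (2). A parabolic stabilizing $e$ is not accidental, so it stabilizes a boundary line of $e$. This gives (3).
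\end{proof}

Part (1) limits backtracking in the tree, as follows.

\begin{fact}
Let $e_0,\dots,e_n$ be sheets such that $e_{i-1}$ and $e_i$ lie on $A_{c_i}$ at distance at least $6\kappa$, with $c_i\ne c_{i+1}$. The geodesic from $e_0$ to $e_n$ is the concatenation of the segments $[e_{i-1},e_i]$, each shortened by less than $\kappa$ at either end.
\end{fact}

Choose $\Delta_0\geq6\kappa$ so that $N(s)$ is hyperbolic with geodesic core whenever $\Delta(s)\geq\Delta_0$, and call such $s$ \emph{long}. For long $s$, the kernel of $\pi_1\partial N\to\pi_1N(s)$ is $\langle s\rangle$. The next lemma is a standard count of arcs.

\begin{lemma}\label{survive}
If $s$ is long, then $\pi_1T$ injects into $\pi_1N(s)$.
\end{lemma}

\begin{proof}
If not, there is a map to $N$ of a disk with $v\geq1$ holes, taking the outer boundary to an essential loop of $T$ pushed off $T$, and the holes to nonzero multiples of $s$. Choose it with $v$ minimal, and transverse to $T$. The preimage of $T$ contains at least $v\Delta(s)/2\geq3\kappa v$ arcs. All are essential, since no sheet meets a plane twice.

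No arc has image homotopic into $\partial N$ relative to its ends. For an arc joining two holes, such a homotopy would merge them. For an arc joining a hole to itself, it would let us discard the holes enclosed by the arc. In each case the new hole maps to a peripheral loop which dies in $N(s)$, hence to a multiple of $s$, and $v$ decreases.

There are fewer than $3v$ parallelism classes of arcs, so one class has more than $\kappa$ members. Lifting it to $\widetilde N$ gives two distinct planes which meet more than $\kappa$ common sheets, contrary to Lemma \ref{kappa}.
\end{proof}

\begin{dfn}
Two distinct sheets are \emph{close} if they are stabilized by a common loxodromic, or lie on a common $A_c$ at distance less than $6\kappa$. A \emph{page} of a possibly infinite cover $E\to N$ is a component of the preimage of $T$, and a \emph{family} is a union of pages. A family is \emph{sparse} if, in the universal cover of each component of $E$, no two sheets over it are close.

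For long $s$, a cover $E$ has \emph{type $s$} if every lift of $s$ is a simple closed curve. Filling along these lifts gives a closed hyperbolic manifold $E(s)$ covering $N(s)$. A family in $E$ has \emph{crossing number $k$} if each lift of $s$ meets it exactly $k$ times.
\end{dfn}

By Lemma \ref{kappa}, close sheets are at distance less than $6\kappa$, and there are finitely many orbits of close pairs. Covers of $E(s)$ restrict to covers of type $s$, and sparseness and crossing numbers are preserved on taking preimages in these. We call a collection of connected subspaces \emph{malnormal} if each is $\pi_1$-injective and any two distinct lifts of its members to a universal cover have trivially intersecting stabilizers. This too passes to covers.

\begin{lemma}\label{book}
Let $P$ be a sparse family in a cover $E$ of type $s$, meeting each lift of $s$ at least twice. Let $U\subset E(s)$ be the union of the filling solid tori with a product neighborhood of $P$. Let $Y$ be the closure of its complement, so that $Y$ is $E$ cut along $P$. Then the components of $Y$ are $\pi_1$-injective in $E(s)$, and those of $U$ form a malnormal collection.
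\end{lemma}

\begin{proof}
The manifold $U$ is a book of $I$-bundles, with pages of negative Euler characteristic and with each meridian crossing the pages at least twice. Hence $\partial U$ is incompressible in $U$. Let $\widetilde Y\subset\widetilde N$ be the universal cover of a component of $Y$. By the action on the Bass--Serre tree of $U\cup Y$, it suffices to show that the components of $\partial\widetilde Y$ are simply connected, and that no $g\neq1$ stabilizes two of them.

A component $B$ of $\partial\widetilde Y$ consists of sheets joined by strips lying in planes. Let $\Gamma_B$ be the graph with these sheets as vertices and these strips as edges. Each strip determines a segment of some $A_c$, of length at least $6\kappa$, and different strips at one sheet lie in different planes. By the Fact, $\Gamma_B$ is a tree, so $B$ is simply connected.

Suppose $g\ne1$ stabilizes $B$ and $B'$. After squaring $g$, it inverts no edge of either tree. If $g$ translates along a line in $\Gamma_B$, then by the Fact it translates along a line in the dual tree, which is covered by shortened strip segments of length at least $4\kappa$. So $g$ stabilizes no sheet, and the same description holds for $B'$. Some segment from $B$ then overlaps one from $B'$ in length at least $2\kappa$. By Lemma \ref{kappa}(1) the two strips lie in one plane. Hence they coincide and $B=B'$.

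Otherwise $g$ stabilizes sheets $e\subset B$ and $e'\subset B'$, and we may assume $e\neq e'$. These are not close, so $g$ is parabolic and both lie on one line $A_c$. No sheet over $P$ separates them, since both border $\widetilde Y$. So a strip joins them, and again $B=B'$.
\end{proof}

We will use Wise's malnormal special quotient theorem in the following form, which combines it with the Dehn filling theorem and residual finiteness; see \cite{Wi,AGM,Os}.

\begin{thm1}[Wise]
Let $H_1,\dots,H_n$ be a malnormal collection of quasiconvex subgroups of a virtually special hyperbolic group $G$. There are finite-index subgroups $\dot H_i<H_i$ such that, for any finite-index normal subgroups $K_i\lhd H_i$ contained in $\dot H_i$, some finite-index normal subgroup of $G$ meets each $H_i$ exactly in $K_i$.
\end{thm1}

\begin{prop}\label{mark}
Let $P$ be a sparse family with crossing number $k\geq2$ in a cover $E$ of type $s$. There is a connected cover $T_0\to T$ with the following property. For each connected regular cover $T'\to T$ factoring through $T_0$, there are a cover $E'\to E$ of type $s$ and a family $P'$ contained in the preimage of $P$ such that
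\begin{enumerate}
\item $P'$ has crossing number one;
\item the pages of $P'$ are quasiconvex and form a malnormal collection in $E'(s)$;
\item each page of $P'$ is isomorphic to $T'$ as a cover of $T$.
\end{enumerate}
\end{prop}

\begin{proof}
We first build a cover $U'$ of the book $U$ of Lemma \ref{book}. On a given solid torus, each circle of $\partial P$ meets the meridian the same number $\delta$ of times, and there are $k/\delta$ circles. Put $q=4k$. Each page has a cover in which every boundary circle has degree $q/\delta$, for the relevant $\delta$. Indeed, attaching disks with cone points of these orders gives a hyperbolic $2$-orbifold, which has a manifold cover. Take copies of these covers so that all pages are covered with one degree $D$, divisible by $q$, and so that the number of copies over each page is divisible by $k$. Mark a fraction $1/k$ of the copies over each page.

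Over each solid torus take $D/q$ copies of its $q$-fold cover. Each copy carries $\delta$ longitudes over each circle of $\partial P$ on that solid torus, all of degree $q/\delta$. Over such a circle there are thus $D\delta/q$ longitudes and equally many boundary circles of page covers. Any bijections between these sets define a cover of $U$. The number of marked boundary circles over the solid torus is
\[
\frac{k}{\delta}\cdot\frac{D\delta}{q}\cdot\frac1k=\frac Dq,
\]
so we may choose the bijections to give each new solid torus exactly one of them. This defines $U'$.

By Lemma \ref{book} and separability, $E(s)$ has a cover in which every component of the preimage of $U$ covers a component of $U'$. The pages over marked pages form a family with crossing number one. Consider the Bass--Serre tree of one of these books, whose vertices are lifts of pages and of solid tori. No solid torus vertex has two marked neighbors. So the geodesic between two marked vertices passes through another page vertex, along two edges whose stabilizers intersect trivially. The marked pages are therefore malnormal in the books, and by Lemma \ref{book} in the closed manifold. Their groups are free, hence geometrically finite, hence quasiconvex.

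Apply Wise's theorem to these groups in each component, and let $T_0$ be a regular cover of $T$ dominating all the covers given by the $\dot H_i$. Given $T'$, take every $K_i$ to be $\pi_1T'$ and pull the marked family back to the resulting cover.
\end{proof}

\section{Introducing the windows}\label{sec:windows}

We write $x$ for the Thurston norm and identify an oriented surface with its dual cohomology class. By Gabai \cite[Corollaries 6.13 and 6.18]{Ga}, $x$ is multiplicative under finite covers and can be computed with singular surfaces. If the boundary of a surface is null-homologous on each boundary torus, then adding boundary-parallel annuli gives a closed surface with the same class and Euler characteristic.

A \emph{piece} of a cover of $N$ is a component of the result of cutting along all its pages.

\begin{dfn}
Let $Z$ be a compact union of pieces in a possibly infinite cover of $N$, and let $DZ$ be its double along its frontier. Let $S\subset Z$ be an oriented family disjoint from the frontier, with $\partial S$ null-homologous in the part of $\partial Z$ lying over $\partial N$. Let $DS\subset DZ$ be the preimage of $S$ under the folding map, with the pulled back coorientation. The pair $(Z,S)$ is a \emph{window} if $DS$ is norm-minimizing in $DZ$.
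\end{dfn}

This condition does not depend on the rest of the cover. Disjoint unions of windows are windows. By multiplicativity of $x$, so are their preimages in finite covers.

\begin{lemma}\label{taut}
If $(Z,S)$ is a window in a finite cover $E$, then $S$ is norm-minimizing in $E$.
\end{lemma}

\begin{proof}
Let $V$ be a closed, incompressible, norm-minimizing surface without spheres in the class of $S$. Isotope it to meet the frontier of $Z$ in curves essential in both. Each resulting part of $V$ has nonpositive Euler characteristic. The double of $V\cap Z$ is in the class of $DS$, so $|\chi(V)|\geq|\chi(V\cap Z)|\geq|\chi(S)|$.
\end{proof}

A virtual retraction makes one tubed surface norm-minimizing in a cover, but that surface meets only a few of the cusps. To reach all the cusps we will spread many such surfaces along a cyclic cover.

\begin{lemma}\label{cyclic}
There are a connected regular cover $N_0\to N$, each of whose pages is sparse, and a primitive class $\phi_0\in H^1(N_0;\Z)$, zero on each piece and nonzero on each boundary torus, with the following property. Every page of the associated infinite cyclic cover $\widehat N$ belongs to a compact, sparse, oriented family $S$ such that $\partial S$ is null-homologous in $\partial\widehat N$ and the class $[S]$ of its image in $N_0$ satisfies
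\begin{equation}\label{bound}
x([S]+j\phi_0)\geq|\chi(S)|\quad\text{for all }j\in\Z.
\end{equation}
\end{lemma}

\begin{proof}
The elements of $\pi$ carrying a given sheet to a close one lie in finitely many nontrivial double cosets of its stabilizer. By separability, a finite-index normal subgroup avoids them all. In the corresponding cover each page is sparse. Consecutive sheets on $A_c$ are close, so each boundary torus of this cover determines a loop without backtracking in the graph dual to the pages. By M.~Hall's theorem the graph has a finite cover in which every elevation of these loops is homologically nontrivial. Let $N_1\to N$ be the induced cover. A generic integral class on the graph gives a primitive $\phi\in H^1(N_1;\Z)$ which is zero on pieces and nonzero on each torus.

Let $N_\infty\to N_1$ be the associated infinite cyclic cover, with deck generator $t$. Its boundary consists of finitely many cylinders. Choose $a>0$ so that $t^a$ preserves each cylinder and shifts the page boundaries along it by at least $8\kappa$ places. For each page of $N_1$ choose a lift $F\subset N_\infty$. Form a closed oriented singular surface $W$ from $F$ and $-t^aF$ by joining each circle of $\partial F$ to its translate along $\partial N_\infty$.

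By the Fact, distinct lifts of $F$ and $t^aF$ in the universal cover $\widetilde W$ map to sheets at distance at least $6\kappa$. So $W$ is $\pi_1$-injective, and no two of its sheets are close. A closed surface is not a virtual fiber of $N$, so $\pi_1W$ is a retract of a finite-index subgroup $G_W<\pi_1N_1$. We may shrink $G_W$, keeping $\pi_1W$ inside it, to arrange the following.
\begin{enumerate}
\item The $G_W$-orbit of the sheets of $\widetilde W$ contains no close pair.
\item The index of $G_W\cap\ker\phi$ in $\ker\phi$ is at least $2|\chi(W)|$.
\end{enumerate}
Both come from separability. For (1), $\pi_1W$ has two orbits of sheets in $\widetilde W$ and contains a finite-index subgroup of the stabilizer of each. So the elements of $\pi$ which carry a sheet of $\widetilde W$ close to a sheet of $\widetilde W$ lie in finitely many double cosets of $\pi_1W$, all nontrivial. For (2), the geometrically finite group $\pi_1W$ has infinite index in $\ker\phi$, whose limit set is the whole sphere.

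Let $N_0$ be a regular cover of $N$ whose group lies in every $G_W$. Let $\phi_0$ be the primitive class proportional to the pullback of $\phi$, and let $b$ be the degree of $\widehat N\to N_\infty$. Then $x(\phi_0)=b\,x(\phi)\geq b$. Lift $W$ to the cover with group $G_W\cap\ker\phi$, and let $\widehat W$ be the preimage of this lift in $\widehat N$. Let $S$ be the family of pages of $\widehat W$. It is sparse by (1), its boundary is null-homologous, and $|\chi(S)|\leq b/2$ by (2). The triangle inequality gives \eqref{bound} for $j\neq0$.

For $j=0$, the retraction gives a map $N_0\to W$ which has degree $\chi(S)/\chi(W)$ on $\widehat W$ and degree zero on tori. It thus has degree $\chi(S)/\chi(W)$ on every closed surface in the class $[S]$, and Kneser's inequality gives \eqref{bound}. Finally, every page of $\widehat N$ lies in a translate of one of these families by the deck group of $\widehat N\to N_1$.
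\end{proof}

\begin{lemma}\label{window}
Each family $S$ of Lemma \ref{cyclic} belongs to a window $(Z,S)$ in $\widehat N$.
\end{lemma}

\begin{proof}
Integrating $\phi_0$ assigns an integer to each piece of $\widehat N$. Divide by a large integer and round down, so that adjacent pieces receive values differing by at most one. The pieces with value $j$ form a compact \emph{layer}. Let $\Pi_j$ be the family separating layers $j$ and $j+1$, cooriented upward. Its image in $N_0$ has class $\phi_0$. By periodicity there is an integer $\lambda\geq\kappa$ such that any two points of $\Pi_j$ are joined by a path strictly between $\Pi_{j-\lambda}$ and $\Pi_{j+\lambda}$.

Let $Z$ be the union of layers $-R,\dots,R$, for large $R$. The manifold $DZ$ is irreducible, with toral boundary. Let $V$ be a closed, incompressible, norm-minimizing surface without spheres in the class of $DS$, meeting all copies of the $\Pi_j$ in curves essential in both. No torus of $V$ lies in one half of $DZ$, since $\pi_1\widehat N$ contains no $\Z^2$. As $|\chi(V)|\leq2|\chi(S)|$, in all but at most $2|\chi(S)|$ layers $V$ consists of annuli.

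Fix one half of $DZ$ and identify it with $Z$. If $R$ is large, there are $u<v$ such that $S$ lies between $\Pi_u$ and $\Pi_v$, and all layers within $6\lambda$ of these two surfaces lie in $Z$ and meet $V$ only in annuli. Let $V_0$ be the part of $V$ between $\Pi_u$ and $\Pi_v$. It suffices to show that $|\chi(V_0)|\geq|\chi(S)|$, since we may then add the two halves.

Suppose $j$ is within $5\lambda$ of $u$ or $v$. A curve of $V\cap\Pi_j$ is homotopic along $V$ into some $\Pi_{j'}$ with $|j-j'|\geq\lambda$. Its class therefore stabilizes more than $\kappa$ sheets and is parabolic. As $T$ has no accidental parabolics, the curve is boundary-parallel in $\Pi_j$. Attach the corresponding annuli to $\partial V_0$, making $V_0$ a singular surface with boundary in $\partial\widehat N$.

Do the same for the parts of $V$ between $\Pi_{u-5\lambda}$ and $\Pi_u$, and between $\Pi_v$ and $\Pi_{v+5\lambda}$. These become $\pi_1$-injective singular annuli with boundary in $\partial\widehat N$. Each is homotopic into $\partial\widehat N$, since a parabolic stabilizes only one plane. So every loop strictly between $\Pi_{u-5\lambda}$ and $\Pi_{v+5\lambda}$ has the same intersection number with $V_0$ as with $V$, hence as with $S$.

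Consider a path in this region with its ends on $\Pi_{u-2\lambda}\cup\Pi_{v+2\lambda}$. By the choice of $\lambda$, its intersection number with $V_0-S$ depends only on which of the two surfaces contains each end. So for some integer $j$, the cycle $V_0-S$ has the same intersection number as $j\Pi_u$ with every loop and every proper line in $\widehat N$. Applying this to preimages of loops in $N_0$ gives $[V_0]=[S]+j\phi_0$. Now \eqref{bound} and Gabai's theorem give $|\chi(V_0)|\geq|\chi(S)|$.
\end{proof}

\begin{prop}\label{seed}
There are a long class $s_0$, an integer $m\geq1$, and a cover $E_0$ which has type $s_0+jmd$ for every $j\in\Z$ and contains
\begin{enumerate}
\item a window $(Z,S)$ with $S$ sparse, and a family $P\subset S$;
\item a sparse family $P^*$ disjoint from $Z$, whose sheets are at distance more than $6\kappa$ from those over $S$.
\end{enumerate}
For each of these types, $P$ and $P^*$ have a crossing number $k\geq2$.
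\end{prop}

\begin{proof}
Since $N_0$ is regular, all its boundary tori correspond to the same lattice $\langle md,w\rangle$, where $\Delta(w)>0$. Each carries the same number $k$ of page boundaries, and $k\geq2$ because pages are sparse.

For each page of $N_0$ choose two lifts to $\widehat N$. Use Lemmas \ref{cyclic} and \ref{window} to put the first lift in the family of a window. Move these windows and the second lifts far apart from one another by deck translations. Project them to the $p$-fold cyclic cover $E_0\to N_0$ determined by $\phi_0$, for a large prime $p$. They remain embedded and far apart. Let $(Z,S)$ be the union of the windows, and let $P$ and $P^*$ be the unions of the first and the second lifts. Then (1) and (2) hold.

For large $p$, the class $\phi_0$ is nonzero modulo $p$ on each torus of $N_0$. So each torus has connected preimage, with lattice $\langle md,pw\rangle$, and this preimage carries exactly $k$ circles of $\partial P$ and $k$ of $\partial P^*$. Put $s_0=pw$. A lift of $s_0+jmd$ meets each of these circles once.
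\end{proof}

\section{Virtually fibering the fillings}\label{sec:fibering}

\begin{dfn}
A long class $s$ is \emph{good} if some cover of type $s$ has a window $(Z,S)$ such that $S$ is sparse and contains a family with a crossing number $k\geq2$.
\end{dfn}

Proposition \ref{seed} gives good classes only in a sublattice. We reach the other cosets by inserting covers of $E_0$ into other covers of $N$.

\begin{lemma}\label{generate}
The good classes generate $H_1(\partial N;\Z)$.
\end{lemma}

\begin{proof}
Let $s$ be any long class. Let $T_0$ be given by Proposition \ref{mark} for the family $P^*\subset E_0$, with type $s_0$. By Lemma \ref{survive} and separability, $N(s)$ has a regular manifold cover whose group meets $\pi_1T$ in a subgroup of $\pi_1T_0$. Removing the cores gives a cover $E$ of type $s$, all of whose pages are isomorphic to one regular cover $T'$ factoring through $T_0$. Let $E'\to E_0$ and $P'$ be given by Proposition \ref{mark} for $T'$.

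Take disjoint copies of $E$ and of $E'$ so that the pages of $E$ and those of $P'$ are equal in number, and pair them off by isomorphisms over $T$. Cut along all these pages, and glue the positive side of each to the negative side of its partner, using a coorientation of $T$. The result $E''$ is a cover of $N$.

Each torus of $E'$ has been cut into a single annulus, which has been inserted into a torus of $E$. Let $b=\Delta(s)|\partial T|$ be the number of times that $s$ meets $T$. Follow a lift of $s$, and at each crossing follow a whole lift of $s_0$ through the inserted annulus. This gives a simple closed curve, so $E''$ has type $s+bs_0$.

The preimage of the window $(Z,S)$ in $E'$ is untouched and is a window in $E''$. Its family remains sparse, because the regluing takes place more than $6\kappa$ away. The preimage of $P$ now has crossing number $bk$. So $s+bs_0$ is good. Since $s_0$ is good and the long classes generate, the lemma follows.
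\end{proof}

For $\psi\colon G\to\Z$, the \emph{Novikov ring} $\widehat{\Q G}^{\psi}$ consists of the formal sums $\sum a_gg$ with finitely many nonzero terms below each level of $\psi$. We will use the following results.
\begin{enumerate}
\item[(A)] Suppose $(Y,R_+,R_-)$ is a connected, irreducible, balanced, taut sutured manifold with infinite fundamental group, and that the sutures and $R_\pm$ are incompressible. Then $(Y,R_+)$ is $\ell^2$-acyclic \cite[Theorem 1.1]{He}.
\item[(B)] A finite acylindrical graph of virtually special hyperbolic groups, with edge groups quasiconvex in the vertex groups, has hyperbolic fundamental group in which the edge groups are quasiconvex \cite{BF,Ka}. This group is therefore virtually special \cite[Theorem 13.3]{Wi}, and so virtually RFRS \cite{Ag08}.
\item[(C)] Let $G$ be a finitely generated RFRS group and $C_*$ a finite, $\ell^2$-acyclic complex of finitely generated free $\Q G$-modules. Then $\widehat{\Q H}^{\psi}\otimes_{\Q H}C_*$ is acyclic for some finite-index $H<G$ and some $\psi\colon H\to\Z$ \cite[Theorem 5.2]{Ki}.
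\item[(D)] If $E$ is a connected cover of $N$ and the Novikov homology of $\theta\in H^1(E;\Z)$ vanishes, then $\theta$ is a fibered class. This is Sikorav's theorem, in the form \cite[Theorem 5.3]{Fi}, together with \cite[Theorem E]{BNS}.
\end{enumerate}

Triangulate $N$ with $T$ as a subcomplex, order the vertices, and lift this structure to all covers. A simplicial cocycle $\psi$ has a primitive on the vertices of a universal cover. The \emph{$\psi$-height} of a simplex is the value of this primitive at its first vertex. If $Y$ is a component of a cover cut along an oriented family, let $\partial_+Y$ be the union of those copies of pages at which the coorientation points out of $Y$.

\begin{lemma}\label{blocks}
Let $s_1,\dots,s_r$ be good. There are covers $E_i$ of type $s_i$, oriented families $P_i\subset S_i\subset E_i$, and integral simplicial cocycles $\psi_i$ on $E_i$ with the following properties.
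\begin{enumerate}
\item Each $P_i$ has crossing number one. All the $P_i$ are identified, as oriented covers of $T$, and the $\psi_i$ agree on them.
\item Both $\psi_i$ and the class dual to $S_i$ vanish on every lift of $s_i$.
\item For each component $Y$ of $E_i$ cut along $S_i$, the complex $C_*(\widetilde Y,\partial_+\widetilde Y;\Q)$ has a $\pi_1Y$-equivariant endomorphism $\eta$ of degree one such that $1-\partial\eta-\eta\partial$ takes each simplex to a combination of simplices of greater $\psi_i$-height.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition \ref{mark} to the covers showing that the $s_i$ are good, with the same $T'$ for all $i$. We obtain covers $E_i$ containing sparse oriented families $S_i$, which are norm-minimizing by Lemma \ref{taut}. Each $S_i$ meets each lift of $s_i$ at least twice, with algebraic intersection number zero. It contains a family $P_i$ with the three properties of Proposition \ref{mark}.

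Add to $E_i$ a second copy in which $S_i$ is reversed. Then exactly half the pages of $P_i$ have orientation agreeing with a fixed orientation of $T$. After taking further copies, all the $P_i$ are isomorphic as oriented covers of $T$. Identify them, and let $X$ be a component of the resulting union of the $E_i(s_i)$. Discard everything outside $X$.

The space $X$ is a graph of spaces, whose vertex spaces are the identified pages and the components of the $E_i(s_i)$. By malnormality, two distinct edges at a $3$-manifold vertex of the Bass--Serre tree have trivially intersecting stabilizers. So the splitting is acylindrical, and $\pi_1X$ is virtually RFRS by (B). A finite cover of $X$ has the same form, with the same crossing numbers, sparseness and norm-minimality. We may thus assume that $G=\pi_1X$ is RFRS.

Let $Y$ be a component of $E_i$ cut along $S_i$. By Lemma \ref{book}, $\pi_1Y$ injects into $G$. Give $Y$ its usual sutured structure. Annuli of $\partial E_i$ between circles of $\partial S_i$ with the same orientation are sutures, and the remaining annuli are added to the adjacent pages to form $R_\pm$. Taken over all $Y$, each of $R_+$ and $R_-$ has the class and Euler characteristic of $S_i$. Hence each $Y$ is taut and balanced, and (A) applies. Since $R_+$ is obtained from $\partial_+Y$ by attaching $\pi_1$-injective annuli along their boundaries, $(Y,\partial_+Y)$ is also $\ell^2$-acyclic.

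Induce the chain complexes of all these pairs up to $G$, apply (C) to their direct sum, and replace $X$ by the cover with group $H$. Over $\Q H$, the complex is the direct sum of those induced from the new pairs $(Y,\partial_+Y)$. Represent $\psi$ by a cocycle on the union of the $E_i$, and let $\psi_i$ be its restrictions. Lifts of $s_i$ bound disks in $X$, so (1) and (2) hold.

The Novikov ring of $\pi_1Y$ is a direct summand of that of $H$ as a $\Q\pi_1Y$-bimodule, as one sees by splitting supports. So the complex of $(Y,\partial_+Y)$ is acyclic over its own Novikov ring. Being finite and free, it has a chain contraction over that ring. Truncating the entries of the contraction at a sufficiently high level gives $\eta$.
\end{proof}

\begin{prop}\label{sum}
Let $s_1,\dots,s_r$ be good. There is a constant $C$ such that for any sum $s=s_{i_1}+\dots+s_{i_n}$ with $n\geq1$, the filling $N(s)$ has a manifold cover of degree at most $Cn$ which fibers transversely to the preimage of the core, with fiber of genus at most $Cn$.
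\end{prop}

\begin{proof}
Take copies of the covers $E_{i_1},\dots,E_{i_n}$ of Lemma \ref{blocks}, and cut the $j$th along $P_{i_j}$. Glue the positive side of each cut to the negative side of the next, in cyclic order. The result $E$ covers $N$, with degree at most $n\max_i\deg E_i$.

Each boundary torus was cut into one annulus, so each torus of $E$ is a cycle of $n$ annuli, one from each copy. The lifts of the $s_{i_j}$ in these annuli join to form simple closed curves. Thus $E$ has type $s$. The $\psi_{i_j}$ combine to give a cocycle $\psi$. The $S_{i_j}$ combine to give an oriented family $S$, with dual class $\sigma$. Both $\psi$ and $\sigma$ vanish on the lifts of $s$, by Lemma \ref{blocks}(2). Since $P_i\subset S_i$, cutting $E$ along $S$ gives only copies of the manifolds $Y$ of that lemma. From now on we replace $E$ by one of its components.

The preimage of $S$ cuts the universal cover of $E$ into chambers, each a copy of some $\widetilde Y$. Give the chambers integer levels, increasing by one across $S$ in the positive direction. Assign each simplex over $S$ to the chamber on its positive side, and each other simplex to the chamber containing it. This identifies $C_*(\widetilde E;\Q)$, as a graded module, with the direct sum of the $C_*(\widetilde Y,\partial_+\widetilde Y;\Q)$. The boundary map is $\partial=\partial_0+\partial_1$, where $\partial_0$ is the sum of the relative boundary maps and $\partial_1$ raises the level by one.

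Apply the maps $\eta$ chamber by chamber. Then
\[
\partial\eta+\eta\partial=1-\varepsilon,\qquad
\varepsilon=(1-\partial_0\eta-\eta\partial_0)-(\partial_1\eta+\eta\partial_1).
\]
The first term of $\varepsilon$ preserves the level and raises $\psi$-height. The second raises the level by one, and lowers $\psi$-height by less than some positive integer $L$. This integer depends only on the finitely many cocycles $\psi_i$ and maps $\eta$.

Put $\theta=\psi+L\sigma$. The function on simplices given by $\psi$-height plus $L$ times the level is equivariant for $\theta$, and $\varepsilon$ raises it by at least one. Hence $1+\varepsilon+\varepsilon^2+\cdots$ converges over the Novikov ring of $\theta$. Over that ring the null-homotopic chain map $1-\varepsilon$ is therefore an isomorphism, and the homology vanishes. By (D), $\theta$ is fibered. It vanishes on the lifts of $s$, so the fibers meet $\partial E$ in meridians of the filling. The fibering thus extends to $E(s)$, transversely to the cores.

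Finally, $\theta$ is represented by a cocycle whose values on edges are bounded independently of the sum. The dual normal surface has boundedly many disks in each tetrahedron, so $x(\theta)$ is at most a constant times $n$. Since fibers are norm-minimizing, the same holds for their genus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have quasi-Fuchsian surfaces of two distinct slopes. So there is $\epsilon>0$ such that every $s$ lies, up to sign, in the cone
\[
\mathcal C=\{s:\Delta(s)\geq\epsilon|s|\}
\]
associated with one of them. As $N(-s)=N(s)$, it suffices to treat the cone of $T$.

By Proposition \ref{seed}, the classes $u=s_0-jmd$ and $v=s_0+jmd$ are good. Take $j$ so large that $\mathcal C-\{0\}$ lies in the interior of the cone they span. By Lemma \ref{generate}, extend $u,v$ to a finite set of good classes generating $H_1(\partial N;\Z)$. The semigroup $\mathcal S$ generated by this set maps onto the finite group $H_1(\partial N;\Z)/\langle u,v\rangle$. Choose a representative in $\mathcal S$ of each coset.

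Let $s\in\mathcal C$ be integral, with coset representative $\rho$. If $|s|$ is large, then $s-\rho$ lies in the cone spanned by $u$ and $v$, and so is a nonnegative integral combination of them. Thus all but finitely many integral points of $\mathcal C$ lie in $\mathcal S$. Each generator has $\Delta\geq1$, so an expression for $s$ has at most $\Delta(s)$ terms, which is at most a constant times $|s|$. Proposition \ref{sum} completes the proof.
\end{proof}

\end{document}
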